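\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\cS{\mathcal S}\def\cK{\mathcal K}\def\cR{\mathcal R}\def\cE{\mathcal E}
\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cM{\mathcal M}\def\cP{\mathcal P}
\def\fK{\mathfrak K}\def\fM{\mathfrak M}\def\fI{\mathfrak i}
\def\al{\alpha}\def\ga{\gamma}\def\ep{\epsilon}\def\ve{\varepsilon}
\def\la{\lambda}\def\om{\omega}\def\si{\sigma}\def\Si{\Sigma}\def\Up{\Upsilon}
\def\ov#1{\overline{#1}}\def\ti#1{\widetilde{#1}}\def\wh#1{\widehat{#1}}
\def\lr#1{\langle#1\rangle}\def\lra{\longrightarrow}
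\def\E{\mathrm E}\def\GW{\mathrm{GW}}\def\sgn{\operatorname{sgn}}
\def\Def{\operatorname{Def}}\def\aut{\operatorname{aut}}\def\lk{\operatorname{lk}}

\begin{document}

\title{Skein-Valued Counts of Real Curves\\ without Positivity Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We refine Niu and Zinger's signed counts of real curves to invariants that record the real
locus of each curve in a Kauffman skein module. The invariants exist in every curve class of
every compact real-orientable symplectic threefold, including classes to which multiple
covers contribute. They do not need the spin condition in the definition of a real orientation,
and they admit real point constraints in all genera. The main tool is a finite multivalued
perturbation of the almost complex structure which ignores a neighborhood of the fixed locus.
\end{abstract}

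\tableofcontents

\section{Introduction}
\label{intro_sec}

Invariant signed counts of real rational curves in threefolds were found by Welschinger~\cite{Wel}.
Georgieva and Zinger~\cite{GZ} constructed real Gromov-Witten invariants of all genera for
real-oriented symplectic threefolds. For a class $B$ with $c_1(B)>0$, Niu and Zinger
\cite[Theorem~1.1]{NZ} proved that the signed number $\E_{h,B}^{X,\phi}$ of embedded real
genus~$h$ curves through conjugate pairs of constraints is an invariant, and that
\begin{equation}\label{NZ_e}
\sum_{g\ge0}\GW_{g,B}^{X,\phi}\,t^{g-1}
=\bigg(\frac{\sinh(t/2)}{t/2}\bigg)^{c_1(B)/2}\sum_{h\ge0}\E_{h,B}^{X,\phi}\,z^{h-1},
\qquad z=2\sinh(t/2).
\end{equation}
These numbers forget how many ovals a curve has and how they are linked, and they allow no real
point constraints. Theorem~\ref{main_thm} below obtains them from a specialization of an
invariant which retains the link and allows real points. It assumes nothing about~$c_1$, and its
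orientation hypothesis is weaker than that of~\cite{NZ}.

Throughout, $(X,\om,\phi)$ is a compact symplectic manifold of real dimension~6 with an involution
satisfying $\phi^*\om=-\om$. We write $M$ for the fixed locus and $\mathcal J_\om^\phi$ for the space
of $\om$-compatible $J$ with $\phi^*J=-J$. A \textsf{symmetric surface} $(\Si,\si)$ is a compact
complex curve, possibly nodal or disconnected, with an anti-holomorphic involution.
A map $u\colon\Si\to X$ is \textsf{real} if $u\circ\si=\phi\circ u$. We put $e(\Si)=-\chi(\cO_\Si)$;
this is $g-1$ if $\Si$ is connected of genus~$g$.

For a complex line bundle $L\to X$, let $L_\phi=L\oplus\phi^*\ov L$, with the conjugation that
exchanges the summands. A \textsf{weak real orientation} is a choice of $L$ and of an isomorphism
$$\psi\colon\Lambda^3_\C TX\lra\Lambda^3_\C(\C\oplus L_\phi)$$
commuting with the conjugations. The fixed part of $\C\oplus L_\phi$ is $\R\oplus L|_M$, so $\psi$
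orients~$M$. A real orientation in the sense of~\cite{GZ}, or in the broader sense of~\cite{GI},
provides such a pair and also a spin structure on $TM\oplus L^*|_M$. The latter exists only if
$w_2(L)|_M=0$. For example, the blowup of $\P^3$ at two or more real points has a weak real
orientation. It has no real orientation, and it contains curves with $c_1=0$.

We next describe the module in which the invariants lie. Let $\Lambda$ be the rational group ring of
$H_2(X-M;\Z)$, with monomials~$T^A$. For $p\in M$, let $m\in H_2(X-M;\Z)$ be the boundary of a small
normal ball, oriented by $J\colon T_pM\to JT_pM$, and put $a=T^{-m}$. Both depend only on the
component of $M$ containing~$p$. A \textsf{$k$-marked link} is a framed unoriented link $K\subset M$,
possibly empty, together with
\begin{itemize}[leftmargin=*]
\item $k$ distinct numbered points of $K$, each with an \textsf{arrow} orienting $K$ at that point, and
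\item an orientation-preserving isomorphism $\theta\colon TM|_K\to\R\oplus L|_K$.
\end{itemize}
Let $\cS_k$ be the $\Lambda[z^{\pm1}]$-module generated by the isotopy classes of $k$-marked links,
with the relations
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item $K_+-K_-=z(K_0-K_\infty)$;
\item $(a-a^{-1})K=z(K\sqcup\bigcirc-K)$;
\item a right-handed full twist of the framing multiplies $K$ by $a$;
\item reversing an arrow, or changing the homotopy class of $\theta$ on one component of $K$,
multiplies $K$ by $-1$.
\end{enumerate}
The links in (S1), and those in (S2), agree outside an oriented coordinate ball. This ball contains no
marked point, the framing in it is the vertical vector~$e_3$, and $\theta$ is the restriction of one
isomorphism defined over the ball. In $K_+$ (resp.~$K_-$), a strand parallel to the first axis passes
above (resp.~below) the second axis. The smoothings $K_0$ and $K_\infty$ lie in the quadrants $x_1x_2<0$
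and $x_1x_2>0$ of the horizontal plane, and $\bigcirc$ is a horizontal circle. Thus (S1)--(S3) are the
Dubrovnik form of the Kauffman relations. Let $\cS_k^+\subset\cS_k$ be the $\Lambda[z]$-span of the
links and
$$\wh\cS_k=\varprojlim_n\ \cS_k/z^n\cS_k^+.$$

Let $u$ be a real embedding which is $J$-holomorphic near $\Si^\si$ and passes through
$p_1,\ldots,p_k\in M$. Make $K=u(\Si^\si)$ into a $k$-marked link by choosing a framing~$f$, arrows,
and~$\theta$. Pushing $u$ off $M$ in the direction $Jf$ gives a class $[u_f]\in H_2(X-M;\Z)$. If $u$ is a
regular solution of one of the counting problems below, the arrows and $\theta$ also determine a sign.
The \textsf{weight}
\begin{equation}\label{weight_e}
\lr u=\sgn(u)\,z^{e(\Si)}\,T^{[u_f]}K\in\cS_k
\end{equation}
is independent of these choices; see Section~\ref{prps_subs}.

A real orientation singles out a homotopy class of $\theta$ along each loop in~$M$. It thus defines a map
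$\ve\colon\wh\cS_0\to\Q((z))$, which sends every $T^A$ and every link with this preferred $\theta$ to~1.
We denote by $\E^X_{h,A}$ the signed counts of embedded complex curves of \cite[Theorem~1.5]{Zi}.

\begin{thm}\label{main_thm}
Suppose $(X,\om,\phi)$ is a compact real symplectic threefold with a weak real orientation,
$B\in H_2(X;\Z)$, $p_1,\ldots,p_k\in M$ are distinct, and $\mu_1,\ldots,\mu_l\in H^*(X;\Z)$ have
degrees at least~3, with
\begin{equation}\label{dim_e}
2k+\sum_{i=1}^l(\deg\mu_i-2)=c_1(B).
\end{equation}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The counts \eqref{Zdfn_e} of perturbed real curves, with the weights~\eqref{weight_e}, define an
element
$$Z_{B,k}(\mu_1,\ldots,\mu_l)\in\wh\cS_k.$$
It does not depend on $J\in\mathcal J_\om^\phi$, on the perturbation, on the pseudocycles dual to
the~$\mu_i$, or on the position of each $p_j$ within its component of~$M$. It is unchanged when $\om$
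is deformed through symplectic forms with $\phi^*\om=-\om$.

\item If $J$ and the constraints are generic, then for every $n$
\begin{equation}\label{enum_e}
Z_{B,k}(\mu_1,\ldots,\mu_l)\equiv\sum_C\,\lr C\sqcup Z_{B-[C],0}\mod z^n\cS_k^+.
\end{equation}
Here $C$ runs over the embedded real $J$-holomorphic curves through the constraints which have
$c_1(C)=c_1(B)$ and $c_1>0$ on each component. The factor $Z_{B-[C],0}$ is represented by links close to
the $J$-holomorphic curves with $c_1=0$, and $\sqcup$ is the bilinear extension of the union of links.

\item Suppose the weak real orientation comes from a real orientation, $k=0$, and $c_1(B)>0$. Let $t_i$
be supercommuting variables of degrees $\deg\mu_i$ with $t_i^2=0$. The coefficient of
$\mathbf T^Bt_1\cdots t_l$~in
$$\log\sum_{A\in H_2(X;\Z)}\ \sum_{I\subset\{1,\ldots,l\}}\ve\big(Z_{A,0}(\mu_I)\big)\,\mathbf T^At_I$$
equals
$$\sum_{h\ge0}\pm\E^{X,\phi}_{h,B}(\mu_1,\ldots,\mu_l)\,z^{h-1}
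+\frac12\sum_{A-\phi_*A=B}\ \sum_{h\ge0}\pm\E^X_{h,A}(\mu_1-\phi^*\mu_1,\ldots,\mu_l-\phi^*\mu_l)\,z^{2h-2}.$$
Each sign depends only on $h$, the curve class, and the degrees of the insertions.
\end{enumerate}
\end{thm}

We set $Z=0$ if \eqref{dim_e} fails; the empty curve gives $Z_{0,0}=\emptyset$. Insertions of degree at
most~2 are omitted because the corresponding numbers $\E^{X,\phi}_{h,B}$ vanish or obey the divisor
relation. By~(3), $Z$ and the complex invariants recover the counts of~\cite{NZ}, and hence the real
GW-invariants in~\eqref{NZ_e}. Curves with $c_1=0$ drop out of~(3). They cannot simply be dropped
from~\eqref{enum_e}, since their real loci link with that of~$C$. Their multiple covers must therefore be
counted even when $c_1(B)>0$, and this is the main difficulty.

A real point constraint forces the relation $a-a^{-1}=z$, which excludes the value $a=1$ used in~(3);
see Proposition~\ref{dot_prp}. At $a=q$ and $z=q-q^{-1}$, we obtain numerical invariants with real points
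in all genera when $M$ is a rationally null-homologous rational homology sphere; see
Proposition~\ref{num_prp}. Signed counts with real points were known in genus~0~\cite{Wel} and in
genus~1~\cite{GZ}.

The idea of matching nodal degenerations with skein relations is due to Ekholm and Shende~\cite{ES1}.
They count curves with Lagrangian boundary in the HOMFLYPT skein module, and they treat multiple covers
in Calabi-Yau threefolds by polyfold methods in~\cite{ES3}. Boundary constraints are added in~\cite{SZ},
and orientations in that setting are studied in~\cite{Pa}. Doubling curves with boundary on $M$ yields
only separating real curves, while \eqref{NZ_e} involves all topological types. The relation between
orientifolds and the Kauffman polynomial was predicted in string theory~\cite{BFM,Ma}. Compensating for a
framing by pushing the complex curve off $M$ is Viro's idea~\cite{Vi}. Our perturbation combines
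domain-dependent almost complex structures, as in~\cite{CM}, with multivalued perturbations, as
in~\cite{Sa}. It depends only on the part of a curve away from~$M$, so it is the same for a curve with a real
node and for its normalization. We use the compactness theorem of~\cite{ES2}, but no polyfolds or
Kuranishi structures.

Two questions are left open. We prove no integrality statement for the factors $Z_{A,0}$ with $c_1(A)=0$,
and we do not identify $\ve(Z_{A,0})$ with real GW-invariants. As for the remaining hypothesis,
Example~\ref{quadric_eg} shows that without it the moduli spaces need not be orientable, even if
$M=\emptyset$.

Section~\ref{overview_sec} defines the count and reduces Theorem~\ref{main_thm}(1) to three propositions,
which are proved in Sections~\ref{orient_sec}--\ref{wall_sec}. The other two parts are proved in
Section~\ref{enum_sec}. Section~\ref{appl_sec} treats real points and gives examples.

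\section{Overview of the proof}
\label{overview_sec}

\subsection{The perturbed equation}
\label{eqn_subs}

Fix $n\in\Z$ and a $\phi$-invariant metric on~$X$. We work with a path of data indexed by $t\in[0,1]$.
It consists of forms $\om_t$, structures $J_t\in\mathcal J^\phi_{\om_t}$, distinct points $p_j(t)\in M$, and
pseudocycle cobordisms $f_i\colon Y_i\to[0,1]\times X$. A \textsf{constrained map} consists of $t$, a
degree~$B$ real map $u$ with $e(\Si)<n$, and points $\zeta_i\in\Si$, $y_i\in Y_i$, $r_j\in\Si^\si$ such that
$$(t,u(\zeta_i))=f_i(y_i),\qquad u(r_j)=p_j(t).$$
The points $\zeta_i$ may be real and may coincide. Stability always refers to the map without marked
points. Let $\fK$ be the space of pairs $(t,u)$, where $u$ is a stable degree~$B$ real $J_t$-holomorphic map
with $e(\Si)<n$ which is non-constant on each connected component and meets the closure of each
constraint. The number of connected components is bounded, and hence so are their genera. Thus $\fK$ is
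compact.

A \textsf{window} $\al$ consists of numbers $h_\al\in\R^+$ and $N_\al\in\Z^+$ and of concentric closed
coordinate balls $O_\al\subset P_\al\subset Q_\al$ in $X$, of radii $1,2,3$, with
$Q_\al\cap\phi(Q_\al)=\emptyset$. In particular, $Q_\al$ misses~$M$. Let $\rho_\al=|\cdot|^2-4$ in these
coordinates, and let $\beta_\al\ge0$ be a smooth function on $X$ which is positive exactly on the interior
of~$Q_\al$. If $u^{-1}(Q_\al)$ contains no node and no critical point of~$u$, define
\begin{equation}\label{H_e}
H_\al(u)=\int_\Si(\beta_\al\circ u)
\bigg(\kappa^2+\frac1{(\rho_\al\circ u)^2+|d(\rho_\al\circ u)|^2}\bigg)dA,
\qquad c_\al(u)=\chi\big(H_\al(u)/h_\al\big).
\end{equation}
The Gauss curvature $\kappa$, the norm, and $dA$ are those of the induced metric, and $\chi\colon\R\to[0,1]$
is a fixed smooth function which is positive exactly on $(-\infty,1)$. The inverse square of the distance to
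a point is not integrable on a surface. Hence $H_\al(u)$ is finite if and only if $u$ is transverse
to~$\partial P_\al$. It is lower semicontinuous, and smooth where it is finite. With $\chi(\infty)=0$, the
function $c_\al$ is therefore smooth wherever it is defined.

If $H_\al(u)\le h_\al$, the \textsf{$\al$-sheets} of $u$ are the components of $u^{-1}(P_\al)$ whose images
meet~$O_\al$. Otherwise, $u$ has no $\al$-sheets. Given a finite system of windows, a \textsf{labeling}
$\iota$ of $u$ is a choice, for each~$\al$, of an injection of the set of $\al$-sheets into
$\{1,\ldots,N_\al\}$. A \textsf{perturbation} $\nu$ consists of $t$-dependent endomorphisms $\nu_{\al,j}$ of
$TX$, for $1\le j\le N_\al$, which anticommute with $J_t$ and are supported in~$O_\al$. It also includes a
small displacement of each constraint, which we suppress from the notation. A labeled real immersion is a
\textsf{solution} if $d_xu$ is complex linear, for every $x\in\Si$, with respect to
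\begin{equation}\label{main_e}
J_x=J_t\exp\bigg(\sum_\al c_\al(u)\sum_{\al\text{-sheets }S}
\big(\mathbf 1_S(x)\,\nu_{\al,\iota(S)}+\mathbf 1_{\si(S)}(x)\,\phi^*\nu_{\al,\iota(S)}\big)\bigg).
\end{equation}
For small $\nu$, these almost complex structures are uniformly tame. Monotonicity then bounds the area of
an $\al$-sheet from below, and so bounds the number of $\al$-sheets. We always take $N_\al$ larger than
this bound.

\begin{dfn}\label{adeq_dfn}
A window $\al$ \textsf{controls} an irreducible component of a stable map $u$ if $H_\al(u)$ is defined and
less than $h_\al$, and the component contains an $\al$-sheet which is embedded by $u$ and whose image meets
the interior of~$O_\al$. A finite system of windows is \textsf{adequate} if every non-constant component of
every element of $\fK$ is controlled by one of them, and the spheres $\partial Q_\al$ and
$\phi(\partial Q_\al)$ are in general position.
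\end{dfn}

\subsection{Three propositions}
\label{prps_subs}

For a real map $u$, let $D_u$ be a Cauchy-Riemann operator on the real sections of $u^*TX$. Write
$\Def\Si$ and $\aut\Si$ for the spaces of first-order deformations and of infinitesimal automorphisms
of~$\Si$, and put
$$\mathrm{Det}(u)=\det(\Def\Si)^\si\otimes\big(\det(\aut\Si)^\si\big)^*\otimes\det D_u.$$

\begin{prp}\label{orient_prp}
An orientation-preserving isomorphism $\theta\colon u^*TM\to\R\oplus u^*L$ over $\Si^\si$ determines an
orientation of $\mathrm{Det}(u)$ with the following properties.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item It is continuous in families, also across nodal domains, and multiplicative under disjoint unions.
For smooth $\Si$, it is reversed if the homotopy class of $\theta$ is changed on one circle.
\item If $\Si$ is connected and $\theta$ is preferred for a real orientation, it agrees with the orientation
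of~\cite{GZ}. If $\Si$ is a conjugate pair of connected curves, it agrees with the complex orientation
given by one of them. Both statements hold up to a sign depending only on the genus, the degree, and the
number of marked points.
\end{enumerate}
\end{prp}

The linearization of the perturbed equation differs from a Cauchy-Riemann operator by an operator of
finite rank, so $\theta$ orients the spaces of regular solutions. The points $\zeta_i$ move in the oriented
surface~$\Si$, and the arrows orient the motion of the~$r_j$. The sign in \eqref{weight_e} is the resulting
sign of intersection with the constraints in $X^l\times M^k$. By (S4), $\lr u$ does not depend on $\theta$
or on the arrows.

To see that it does not depend on $f$, model $u$ by the third axis in $\C^3$, with coordinate $r+\fI r'$.
The imaginary part of the push-off is $(b(r')f(r),r')\in\R^2\times\R$, where $b$ is a bump function. If $f$
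makes one counterclockwise turn as $r$ increases, the direction of this vector covers $S^2$ with degree~$+1$.
A right-handed twist thus adds $m$ to $[u_f]$, which cancels the factor $a=T^{-m}$ in~(S3).

An \textsf{ordinary real node} of an immersion is a point of $M$ with exactly two preimages, at which the
tangent lines are distinct. Let $\ov\fM$ be the space of isomorphism classes of constrained immersions that
are solutions for at least one labeling. We include in $\ov\fM$ the maps with $e<n$ obtained from these by
identifying the two preimages of an ordinary real node. Such a map has the same sheets and the same numbers
$c_\al$ as its normalization.

The sheets of a map near $u\in\ov\fM$ correspond to some of the sheets of~$u$. A labeling $\iota$ of $u$
thus labels all nearby maps. We call the resulting set of solutions near $u$ the \textsf{branch}
$\fM_\iota$; it may be empty.

\begin{prp}\label{moduli_prp}
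Adequate systems exist. For an adequate system and a sufficiently small generic perturbation:
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $\ov\fM$ is compact, and each branch is a one-manifold whose boundary consists of regular solutions
at $t=0,1$;
\item all elements of $\ov\fM$ are embeddings, except for finitely many immersions with one ordinary real
node and the associated maps from nodal domains. The exceptions have $0<t<1$, and no marked point maps to
the node.
\end{enumerate}
This remains true if $\nu$ is prescribed at $t=0,1$ to be a small generic perturbation for a subsystem which
is adequate at that value of~$t$, extended by zero.
\end{prp}

At $t=0,1$, we define
\begin{equation}\label{Zdfn_e}
Z^{(t)}=\sum_u\frac1{\#\{\text{labelings of }u\}}\sum_{\iota:\ (u,\iota)\text{ is a solution}}\lr{u,\iota}
\ \in\ \cS_k/z^n\cS_k^+,
\end{equation}
where $\lr{u,\iota}$ is \eqref{weight_e} with the sign of the equation labeled by~$\iota$. Along a branch,
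a local choice of $\theta$ and of arrows gives an orientation and a function $z^{e(\Si)}T^{[u_f]}K$. This
function is locally constant away from the exceptional points. Its \textsf{jump} at such a point, taken in
the positive direction, is independent of the choices.

\begin{prp}\label{wall_prp}
Let $(\ti u,\iota)$ be an exceptional solution with smooth domain $\ti\Si$, and let $u$ be the associated map
from a nodal domain. The jump at $\ti u$ lies in $z^{e(\ti\Si)+1}\cS_k^+$. If $e(\ti\Si)+1<n$, the jumps at
$\ti u$ and at $u$ along the branches labeled by $\iota$ add up to zero.
\end{prp}

\begin{proof}[\bf Proof of Theorem~\ref{main_thm}(1)]
Near each $u\in\ov\fM$, form the average of the branches $\fM_\iota$ over all labelings of~$u$. The
restriction of a uniformly distributed injection to a subset is uniformly distributed. These local averages
therefore agree on overlaps, and they make $\ov\fM$ a compact weighted branched one-manifold as in
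\cite[Section~5]{Sa}.

Take a partition of unity $\{g_b\}$ subordinate to these neighborhoods, smooth along the branches and
locally constant near the exceptional points. Integrate $z^{e}T^{[u_f]}K\,dg_b$ over the averaged branches;
the values lie in a finite-dimensional subspace of $\cS_k\otimes\R$. The sum over $b$ vanishes, since
$\sum dg_b=0$. By the fundamental theorem of calculus, it is also $Z^{(1)}-Z^{(0)}$ minus the sum of the
averaged jumps. The maps $\ti u$ and $u$ have the same labelings, so Proposition~\ref{wall_prp} gives
$Z^{(0)}=Z^{(1)}$ modulo $z^n\cS_k^+$.

Applied to a constant path of data, this shows that the count is the same for all sufficiently small
generic perturbations. By the last sentence of Proposition~\ref{moduli_prp}, it also shows that enlarging an
adequate system does not change the count. Now take any two sets of data, with adequate systems $\mathcal W_0$
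and~$\mathcal W_1$, and join them by a path. Choose a system $\mathcal W$ which is adequate for the path and in
general position with each of $\mathcal W_0$ and~$\mathcal W_1$. At $t=0,1$, the counts for $\mathcal W_t$,
$\mathcal W_t\cup\mathcal W$, and $\mathcal W$ agree, and the two counts for $\mathcal W$ agree with each other.
Finally, a system adequate for $n+1$ is adequate for~$n$. The counts thus define an element of~$\wh\cS_k$.
\end{proof}

\section{Orientations}
\label{orient_sec}

\subsection{The Mumford isomorphism}

All determinant lines are graded and commute by the Koszul rule. For a nodal complex curve $\Si$, put
$\la(\Si)=\det H^0(\cO_\Si)\otimes\det H^1(\cO_\Si)^*$ and
$$\cK(\Si)=\det\Def\Si\otimes(\det\aut\Si)^*\otimes\la(\Si),\qquad
\cR(\Si)=\la(\Si)^{-6}\otimes\!\!\bigotimes_{\text{nodes }\{x,y\}}\!\!(T_x\otimes T_y),\qquad
\cE=\cK\otimes\cR^{-2}.$$
Here $T_x,T_y$ are the tangent lines of the two branches. The line $\cK$ has even degree $2e(\Si)$, and we
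regard $\cR$ as ungraded. In a versal family, the last factor of $\cR$ is the fiber of $\cO(\delta)$, where
$\delta$ is the divisor of nodal curves.

Let $\ti\Si$ be the normalization of $\Si$ at one node $\{x,y\}$. Let $\Def'\Si$ consist of the deformations
preserving this node, and let $\cQ=(\C1_x\oplus\C1_y)/\C(1_x+1_y)$. There are exact sequences
\begin{gather*}
0\to\aut\Si\to\aut\ti\Si\to T_x\oplus T_y\to\Def'\Si\to\Def\ti\Si\to0,\\
0\to\Def'\Si\to\Def\Si\to T_x\otimes T_y\to0,\qquad
0\to\cO_\Si\to\cO_{\ti\Si}\to\cQ\to0.
\end{gather*}
They identify $\cK(\Si)$ with $\cK(\ti\Si)\otimes\det(T_x\oplus T_y)\otimes(T_x\otimes T_y)\otimes\cQ^*$.
We identify the product of the last three factors with $(T_x\otimes T_y)^2$ by
\begin{equation}\label{block_e}
(v\wedge v')\otimes(v\otimes v')\otimes1_x^{-1}\longmapsto(v\otimes v')^2,\qquad v\in T_x,\ v'\in T_y.
\end{equation}
This is symmetric in $x$ and $y$, because $1_y=-1_x$. The lines $\la(\Si)$ and $\la(\ti\Si)$ are identified
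up to sign, so their sixth powers are identified canonically. We obtain an isomorphism
$\ga\colon\cE(\ti\Si)\to\cE(\Si)$. The left side of \eqref{block_e} has even degree, so the isomorphisms
$\ga$ for different nodes commute.

\begin{lmm}\label{Mumford_lmm}
There are nonzero elements $\Up(\Si)\in\cE(\Si)$ which are holomorphic in families, are preserved by
holomorphic and anti-holomorphic isomorphisms, and satisfy
$$\ga\big(\Up(\ti\Si)\big)=\Up(\Si),\qquad\Up(\Si\sqcup\Si')=\Up(\Si)\otimes\Up(\Si').$$
\end{lmm}

\begin{proof}
Let $g\ge3$. The canonical bundle of the stack $\ov\cM_g$ is $\la^{13}\otimes\cO(-2\delta)$
\cite[Theorem~2]{HM}. Thus $\cE$ has a nowhere zero section $\Up_g$ over $\ov\cM_g$, unique up to a
constant. Choose $\Up_3$ to be invariant under conjugation.

The ratio of $\Up_{g+1}$ to $\ga(\Up_g)$ is a nowhere zero regular function of a stable genus~$g$ curve $\Si$
and two distinct smooth points on it. For smooth $\Si$, its divisor on $\Si\times\Si$ is a principal multiple
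of the diagonal, and so vanishes. The ratio therefore descends to $\ov\cM_g$ and is constant. We normalize
$\Up_{g+1}$ inductively to make it~1.

Given any nonempty $\Si$, glue disjoint pairs of smooth points until the curve is connected and stable of
genus $g\ge3$. Define $\Up(\Si)$ by pulling back $\Up_g$ through the maps~$\ga$. Gluing further pairs does not
change the result. Any two choices of pairs are disjoint from a third, so $\Up(\Si)$ is well defined. It has
all the required properties except possibly the last.

The ratio of $\Up(\Si\sqcup\Si')$ to $\Up(\Si)\otimes\Up(\Si')$ is unchanged by gluing points within $\Si$ or
within~$\Si'$, and it is holomorphic on $\ov\cM_g\times\ov\cM_g$. It is thus a universal real constant~$c$.
Replace $\Up$ by $c\Up$, and set $\Up(\emptyset)=1$.
\end{proof}

If $\Si$ is symmetric, we orient the real line $\cK(\Si)^\si$ by
\begin{equation}\label{Kor_e}
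\ep_0^{\,e(\Si)}\,\Up(\Si)\otimes r^2,\qquad 0\ne r\in\cR(\Si)^\si.
\end{equation}
The universal sign $\ep_0$ will be fixed in Lemma~\ref{node_lmm}.

\subsection{Proof of Proposition~\ref{orient_prp}}

Rescale $\theta$ so that its determinant is~$\psi$. The quotient $\Si/\si$ is a two-complex, and
$\mathrm{SL}_3\C$ is 2-connected. Hence $\theta$ extends, uniquely up to homotopy, to an isomorphism
$$\Theta\colon u^*TX\lra\C\oplus u^*L_\phi$$
which has determinant $\psi$ and commutes with the conjugations. The real sections of $u^*L_\phi$ are the
sections of $u^*L$, so this summand has a complex orientation on its determinant line. Thus $\Theta$ identifies
the orientations of $\det D_u$ with those of $\la(\Si)^\si$, and \eqref{Kor_e} orients $\mathrm{Det}(u)$.

Continuity and multiplicativity follow from Lemma~\ref{Mumford_lmm}, since all the factors have even degree.
A change of $\theta$ on one circle changes $\Theta$ by an automorphism supported near a real point. After
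pinching off a real sphere there, it becomes the change of the spin structure on the boundary of a disk.
This reverses the orientation \cite[Section~8.1]{FOOO}, which proves~(1).

Over a surface, $L\oplus L^*$ has a unique homotopy class of trivializations of determinant~1. Together
with~$\Theta$, it trivializes $u^*(TX\oplus L_\phi^*)$. By definition, $\theta$ is preferred if this
trivialization induces the given spin structure. It is then the trivialization used in
\cite[Section~5]{GZ} to compare $\det D_u$ with $\la(\Si)^\si$. The trivialization of $L\oplus L^*$ is complex
linear, so that comparison differs from ours by a sign depending only on the indices.

The other ingredient in~\cite{GZ} is an orientation of $\cK^\si$ over the real Deligne-Mumford space of
genus~$h$ curves with conjugate pairs of marked points, continuous across the codimension-one strata. This
space is connected: each oval can be removed by passing through an isolated real node, and the curves without
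real points form a connected set. That orientation therefore agrees with \eqref{Kor_e} up to one sign.

For a conjugate pair, $\Theta$ is a complex isomorphism over the chosen half. Our orientation for $u^*L_\phi$
differs from the complex orientation over this half by the parity of the complex index of $u^*\phi^*\ov L$.
The two orientations of $\cK^\si$ differ by a constant, since the moduli space of genus~$h$ curves is connected.
This proves~(2).\qed

\subsection{The sign at a node}
\label{node_subs}

Let $\ti u$ and $u$ be as in Proposition~\ref{wall_prp}, with node $p\in M$. Choose $\theta$ along the real
locus and over a ball around~$p$, and choose arrows. This orients both branches. Let $\ti u_\tau$ be a positive
parametrization of the branch through $\ti u=\ti u_0$.

Take coordinates on $X$ near $p$, depending smoothly on~$t$, in which $\phi$ is the conjugation of~$\C^3$,
$M=\R^3$ as an oriented manifold, and $J_t=\fI$ along~$M$. Take holomorphic coordinates $x,y$ at the two
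preimages of $p$ such that $\si(x,y)=(\bar x,\bar y)$ or $\si(x,y)=(\bar y,\bar x)$. These are the
\textsf{hyperbolic} and the \textsf{elliptic} case. In both, the real smoothings of the node are $xy=s$ with
$s\in\R$. Define a germ $F\colon\R^3\to\R^3$ and a sign $\eta$ by
\begin{equation}\label{F_e}
\begin{aligned}
F(\tau,x,y)&=\ti u_\tau(x)-\ti u_\tau(y),&\quad\eta&=-\sgn\det d_0F&\quad&\text{(hyperbolic; $x,y\in\R$)},\\
F(\tau,x)&=2\operatorname{Im}\ti u_\tau(x),&\eta&=\sgn\det d_0F&&\text{(elliptic; $x\in\C$)}.
\end{aligned}
\end{equation}
We show in Section~\ref{pf_subs} that $d_0F$ is invertible and that $s$ is a coordinate on the branch
through~$u$.

\begin{lmm}\label{node_lmm}
For one choice of $\ep_0$ in \eqref{Kor_e}, the coordinate $\eta s$ is positive at every node.
\end{lmm}

\begin{proof}
The deformation problem of $u$ is obtained from that of $\ti u$ by adding the variables in
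$(T_x\oplus T_y)^\si\oplus(T_x\otimes T_y)^\si$ and the matching equation, which has values in
$(T_pX\otimes\cQ)^\si$. Let $v=\partial_x$ and $v'=\partial_y$. We orient these three spaces by
$$\begin{array}{llll}
(v,\,v'),&v\otimes v',&T_pM\otimes1_x&\text{in the hyperbolic case},\\
(v+v',\,\fI v-\fI v'),\quad&v\otimes v',\quad&T_pM\otimes\fI1_x\quad&\text{in the elliptic case}.
\end{array}$$
In these coordinates, the matching equation is $F=0$. There are three new variables and three new equations.
Hence these orientations and $\partial_\tau$ induce the orientation $\ep_1(\sgn\det d_0F)\partial_s$, where
$\ep_1$ depends only on conventions.

We compare this with the orientation of Proposition~\ref{orient_prp}, using one isomorphism $\Theta$ for $u$
and~$\ti u$. On the summand $u^*L_\phi$, the matching equation is complex linear in the section of~$u^*L$, and
so it respects the complex orientations. What remains is to compare the bases above with the left side
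of~\eqref{block_e}. They agree in the hyperbolic case. In the elliptic case,
$$\big((v+v')\wedge(\fI v-\fI v')\big)\otimes(v\otimes v')\otimes(\fI1_x)^{-1}
=-2\,(v\wedge v')\otimes(v\otimes v')\otimes1_x^{-1}.$$
The vector $v\otimes v'$ is real in both cases, and $e(\Si)=e(\ti\Si)+1$. By Lemma~\ref{Mumford_lmm}, the
positive direction is thus $-\ep_0\ep_1\eta\,\partial_s$ in both cases. Take $\ep_0=-\ep_1$.
\end{proof}

\section{Proof of Proposition~\ref{moduli_prp}}
\label{analysis_sec}

\subsection{Windows and limits}
\label{limit_subs}

Let $(t,u)\in\fK$, and fix a non-constant component of~$u$. Its image contains a point which is not in~$M$ and
is not the image of a node or a critical point. A small window centered there controls the component, if
$h_\al$ is large. Choose such a window for every non-constant component.

These windows also control the non-constant components of all maps sufficiently Gromov-close to~$u$. Indeed,
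the convergence is smooth near $u^{-1}(Q_\al)$. Moreover, a non-constant component has area bounded below, so
its limit contains a non-constant component of~$u$. Since $\fK$ is compact, finitely many windows control all
of its elements. They still do so after being moved slightly into general position. Thus adequate systems exist.

Fix one. The endomorphisms $\nu_{\al,j}$ vanish near $\partial P_\al$. Hence there is $\delta_0>0$ such that
every solution has the following property.
\begin{enumerate}[label=(L),leftmargin=*]
\item On a connected subset of $\Si$ whose image has diameter less than $\delta_0$, the map $u$ is holomorphic
for a single almost complex structure on~$X$. This structure belongs to a $C^\infty$-compact family, which is
close to $\{J_t\}$ if $\nu$ is small.
\end{enumerate}
Consider a disk or a cylinder on which $u$ has small energy. By the length-area inequality, a slightly smaller
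one has short boundary. By monotonicity, its image has diameter less than~$\delta_0$. The mean value
inequality, the decay estimate for long cylinders, and the removal of singularities \cite[Chapter~4]{McS}
therefore apply to it. These are the analytic inputs of Gromov's compactness theorem, which thus holds for maps
satisfying~(L). The limits satisfy (L) as well.

As $\nu\to0$, constrained solutions and their limits subconverge to elements of~$\fK$. For sufficiently
small~$\nu$, every non-constant component of a constrained solution, or of a limit of such solutions, is
therefore controlled by a window. We assume this from now on.

A \textsf{ghost} of a stable map is a connected component of the union of its constant irreducible components.

\begin{thm}[{\cite[Theorems~1.1 and~1.5, Remark~1.9]{ES2}}]\label{ghost_thm}
Suppose maps $u_i$ without ghosts Gromov-converge to a stable map with a ghost~$G$, and are $J$-holomorphic on
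the part of the domain converging to a neighborhood of~$G$. Then $G$ is attached to the non-constant part of
the limit at a critical point, or at two points with the same tangent line in~$X$, or at three or more points.
\end{thm}

The same holds if $J$ is replaced by a $C^\infty$-convergent sequence~$J_i$. A subsequence lies on a smooth
path, and the parameter of the path can be made a coordinate of the target $X\times\C$, in which each map is
constant. By (L), Theorem~\ref{ghost_thm} thus applies to our solutions.

\begin{lmm}\label{window_lmm}
Suppose solutions $u_i$ converge to a stable map~$u$, and $H_\al(u_i)\le h_\al$ for all~$i$. Then no node or
critical point of $u$ maps to the interior of~$Q_\al$, and $u$ is transverse to~$\partial P_\al$.
\end{lmm}

\begin{proof}
Let $G$ be a connected component of the preimage of an interior point of~$Q_\al$. It is a point or a ghost,
and it meets $b\ge1$ non-constant branches, of multiplicities $m_1,\ldots,m_b$. Small circles of radius $r$ on
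these branches cut out a connected piece $A_i$ of the domain of~$u_i$. Its genus $g$ is the arithmetic genus
of~$G$, or zero if $G$ is a point. Let $i\to\infty$ and then $r\to0$. The total geodesic curvature of the
$j$-th circle tends to $2\pi m_j$, so the Gauss-Bonnet formula gives
$$\int_{A_i}\kappa\,dA\lra2\pi\Big(2-2g-b-\sum_jm_j\Big).$$
The area of $A_i$ tends to zero, and $\int_{A_i}\kappa^2dA$ is bounded by~\eqref{H_e}. By the Cauchy-Schwarz
inequality, the limit above is zero. Hence $g=0$ and $b=m_1=1$. By stability, $G$ is a smooth non-critical
point. The convergence is thus smooth over the interior of~$Q_\al$. Fatou's lemma, applied to the second term
in~\eqref{H_e}, gives the transversality.
\end{proof}

\subsection{Transversality}

The function $c_\al$ can be discontinuous at a map with a node or a critical point on~$\partial Q_\al$. We deal
with this by treating its limiting value as an unknown. A \textsf{generalized solution} consists of $t$, a
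degree~$B$ real map $u$ from a smooth domain, and a division of the windows into three types:
\begin{itemize}[leftmargin=*]
\item \textsf{off}: the coefficient of the window is zero;
\item \textsf{on}: $u$ is an immersion over $Q_\al$, and the coefficient is $c_\al(u)$;
\item \textsf{free}: the coefficient is an independent variable in $(-1,2)$.
\end{itemize}
For each window that is not off, $u$ is transverse to~$\partial P_\al$, and some components of $u^{-1}(P_\al)$
carry distinct labels. We require that $u$ be holomorphic for \eqref{main_e} with these coefficients and
labels. We also require that each component of the domain be controlled by a window that is on, through a
labeled sheet.

\begin{lmm}\label{trans_lmm}
For generic $\nu$, the generalized solutions with $b$ free windows form a transversely cut out manifold of
dimension $c_1(B)+1+b$. Consider finitely many points $x_i$ in distinct $\si$-orbits, with nonzero tangent
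vectors~$v_i$ that are real if $x_i$ is. The evaluation of the pairs $(u(x_i),du(v_i))$, in $TX$ for non-real
$x_i$ and in $TM$ for real~$x_i$, is transverse to any given countable collection of submanifolds, which may
depend on~$t$.
\end{lmm}

\begin{proof}
Near a given map, the sheets in \eqref{main_e} can be replaced by fixed open subsets of the domain. The
equation is then a smooth Fredholm problem on a Sobolev space of high order. An automorphism of a labeled map
fixes the controlling sheets pointwise, and so is trivial. By the Sard-Smale theorem, it suffices to show that
the linearization $\mathbf D$ in $(u,\nu)$ and the evaluation are jointly surjective.

Suppose a distribution $\Xi$ and a linear function $\ell$ of the vectors $\xi(x_i)$ and $\nabla_{v_i}\xi$
satisfy
$$\lr{\Xi,\mathbf D(\xi,\dot\nu)}=\ell(\xi)\qquad\text{for all }\xi,\dot\nu.$$
Labels are distinct, so a variation of $\nu_{\al,\iota(S)}$ affects only $S$ and~$\si(S)$. A controlling sheet
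is embedded and has $c_\al(u)>0$. Taking $\xi=0$, we find that $\Xi$ vanishes on a nonempty open subset of each
component.

The operator $\mathbf D(\cdot,0)$ is a Cauchy-Riemann operator $D_u$ plus terms $dc_\al(\xi)R_\al$, where
$R_\al$ is the derivative of the equation in the coefficient of~$\al$. If $c_\al(u)=0$, then $dc_\al=0$,
because $c_\al\ge0$. If $c_\al(u)>0$, then $R_\al$ is the effect of rescaling the $\nu_{\al,j}$, and so $\Xi$
annihilates it. Thus $D_u^*\Xi=\ell$. By unique continuation, $\Xi$ is supported at the points~$x_i$. If it were
nonzero, $D_u^*\Xi$ would involve a derivative of order at least two, or a first derivative transverse
to~$v_i$. Neither occurs in~$\ell$. Hence $\Xi=0$ and $\ell=0$.
\end{proof}

\subsection{The structure of the moduli space}
\label{pf_subs}

Let constrained solutions $u_i$ converge to a stable map $u_\infty$, and let $\ti u$ be the normalization of
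its non-constant part. A \textsf{singular value} of $\ti u$ is a critical value or a point with at least two
preimages. By Theorem~\ref{ghost_thm}, every node and every ghost of $u_\infty$ maps to a singular value.

Pass to a subsequence such that each $c_\al(u_i)$ converges and each inequality $H_\al(u_i)\le h_\al$ holds for
all $i$ or for none. If it holds for none, declare $\al$ off. Otherwise Lemma~\ref{window_lmm} applies, and we
may assume that the labeled $\al$-sheets converge. Declare $\al$ free if a node or a critical point of $u_\infty$
maps to~$\partial Q_\al$, and on if not. In the last case, $c_\al(u_i)\to c_\al(\ti u)$. This makes $\ti u$ a
generalized solution.

We now count conditions by Lemma~\ref{trans_lmm}, subtracting the parameters of the points on the domain.
Conjugate singular values are counted once.
\begin{itemize}[leftmargin=*]
\item Outside $M$, a double point imposes $6-4=2$ conditions, and a critical point imposes $6-2=4$. If the
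singular value lies on $b'$ of the spheres $\partial Q_\al$ and $\phi(\partial Q_\al)$, general position gives
$b'$ more.
\item A point of $M$ with $d$ preimages imposes $2d-3$ conditions. A critical preimage adds at least~3. If
$d=2$, the coincidence of the tangent lines adds~2. Thus an ordinary real node imposes one condition, and every
other singular value in $M$ imposes at least two.
\item The constraints are displaced independently, so they are transverse to the evaluation maps of all these
strata. By \eqref{dim_e}, they impose $c_1(B)$ conditions. Meeting a constraint at a singular value adds at
least~1. Meeting the limit set of a pseudocycle adds at least~2.
\end{itemize}
Each free window has a singular value on its sphere~$\partial Q_\al$. The conditions from the spheres therefore
use up all the free coefficients, and at most one dimension is left for the remaining conditions. It follows
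that $\ti u$ has no singular value outside~$M$, and hence no free window. It has at most one singular value,
which is an ordinary real node away from the marked points, and it misses the limit sets. At $t=0,1$, there is
one parameter fewer and no singular value at all. If $\nu$ is prescribed there from a subsystem, we apply this
count to the subsystem.

By Theorem~\ref{ghost_thm}, $u_\infty$ has no ghosts. It is thus $\ti u$, or $\ti u$ with the preimages of the
node identified. The convergence is smooth over every~$Q_\al$, so all the coefficients equal~$c_\al(\ti u)$.
Hence $u_\infty\in\ov\fM$. By Lemma~\ref{trans_lmm}, the branches through maps with smooth domains are
one-manifolds, and $d_0F$ in \eqref{F_e} is invertible.

It remains to describe a branch through a map $u$ with a nodal domain. Near the node, the equation is the
usual one for~$J_t$. Regard the coefficients as extra variables, subject to the conditions that they
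equal~$c_\al(u)$. Like the constraints, these are finitely many smooth conditions on the map away from the node.
Since $d_0F$ is invertible, the linearized problem with the node preserved is an isomorphism. The standard
gluing theorem for a real node then applies; see \cite[Chapter~10]{McS} and \cite[Section~6]{Liu}. It gives
exactly one nearby solution $u_s$ for each small smoothing parameter~$s$. This solution is regular at fixed~$s$,
and the signs of these isomorphisms agree under linear gluing.

Make a linear change of the coordinates of Section~\ref{node_subs} so that the two tangent lines at the node
span $\C^2\times0$.

\begin{lmm}\label{neck_lmm}
If $r$ is small and $s\ne0$ is sufficiently small, the first two coordinates of $u_s$ embed the neck
$\{xy=s,\ |x|,|y|\le r\}$ into~$\C^2$.
\end{lmm}

\begin{proof}
Put $\varrho=|x|+|y|$, and use the cylindrical metric on the neck. By \cite[Lemma~4.7.3]{McS} and elliptic
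regularity, $du_s$ and its derivatives are $O(\varrho^{3/4})$, uniformly in~$s$. The mean $p_s$ of $u_s$ over
the circle $|x|=|y|$ is real, so $J_t(p_s)=\fI$. Since $u_s-p_s=O(\varrho^{3/4})$, we get
$\bar\partial u_s=O(\varrho^{3/2})$, along with its derivatives. Integrate the Fourier modes $0,\pm1$ from this
circle and the other modes from the ends. This gives
$$u_s=p_s+A_sx+A_s'y+O(\varrho^{3/2})\qquad\text{in }C^1,$$
where $A_s$ and $A_s'$ converge to the tangent vectors of the two branches. In the metric induced from
$\C^2\ni(x,y)$, the error has Lipschitz constant $O(r^{1/2})$. Intrinsic and extrinsic distances on the neck are
uniformly comparable, and the claim follows.
\end{proof}

Thus $u_s$ is an embedding for small $s\ne0$. The immersions with a node are therefore isolated in each branch
and do not accumulate at maps with nodal domains. By the compactness proved above, there are finitely many of
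them. This completes the proof of Proposition~\ref{moduli_prp}.\qed

\section{Proof of Proposition~\ref{wall_prp}}
\label{wall_sec}

We keep the coordinates of Lemma~\ref{neck_lmm} and write $e=e(\ti\Si)$. Frame the real loci by $e_3$ near the
node, and continuously in $s$ and $\tau$ elsewhere. Let $A\in H_2(X-M;\Z)$ be the class of the nodal map $u$
pushed in the direction $Jf$, and so in the direction $\fI e_3$ near the node.

The embedding of Lemma~\ref{neck_lmm} commutes with the conjugations. If the first two coordinates of $u_s$ are
real at a point of the neck, the point is therefore fixed by~$\si$, and the third coordinate is real too. Any
positive push in the direction $\fI e_3$ thus moves the neck off~$M$. We may take its size independent of~$s$
and let $s\to0$. It follows that $[(u_s)_f]=A$ for both signs of~$s$.

\medskip\noindent
\textit{The hyperbolic case.} Arrange that $\partial_x\ti u=e_1$ and $\partial_y\ti u=e_2$ at the node. Then
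$$\det d_0F=\det(\partial_\tau F,e_1,-e_2)=-\partial_\tau F_3,$$
so the first strand lies above the second when $\eta\tau>0$. The argument of the previous paragraph, applied to
each branch separately, gives $[(\ti u_\tau)_f]=A$. The jump at $\ti u$ is thus
$$\eta\,z^eT^A(K_+-K_-).$$
By Lemma~\ref{neck_lmm}, the real locus of $u_s$ is $K_\infty$ for $s>0$ and $K_0$ for $s<0$. By
Lemma~\ref{node_lmm}, the jump at $u$ is $\eta\,z^{e+1}T^A(K_\infty-K_0)$. Both claims follow from~(S1).

\medskip\noindent
\textit{The elliptic case.} The real locus $K$ of $\ti u_\tau$ stays away from the node. As $\tau$ increases
through zero, the first branch crosses $M$ and changes the class in $H_2(X-M;\Z)$ by~$\eta m$. The conjugate
branch contributes the same amount, since both $\si$ and $-\mathrm{id}_{\R^3}$ reverse orientation. For
$\tau\ne0$, one branch passes $M$ on the side of $\fI e_3$ and the other on the side of~$-\fI e_3$. The class
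$A$ is obtained by moving exactly one of them across. Hence $[(\ti u_\tau)_f]=A+\sgn(\eta\tau)m$, and the jump
at $\ti u$ is
$$\eta\,z^eT^A(T^m-T^{-m})K=-\eta\,z^eT^A(a-a^{-1})K.$$
The real locus of the neck is $|x|^2=s$. By Lemma~\ref{neck_lmm}, the real locus of $u_s$ is $K\sqcup\bigcirc$
for $s>0$ and $K$ for $s<0$. By Lemma~\ref{node_lmm}, the jump at $u$ is
$\eta\,z^{e+1}T^A(K\sqcup\bigcirc-K)$. Both claims follow from~(S2).\qed

\section{Comparison with counts of embedded curves}
\label{enum_sec}

\begin{proof}[\bf Proof of Theorem~\ref{main_thm}(2)]
A reduced real curve has injective points outside $M$ on every component. Lemma~\ref{trans_lmm} and the count
of Section~\ref{pf_subs} therefore apply to reduced real $J$-holomorphic curves, with $J$ varied in place
of~$\nu$ and with no parameter~$t$. For generic choices, every irreducible curve has $c_1\ge0$, and those with
$c_1=0$ miss the constraints. A reduced real curve through all the constraints has $c_1\ge c_1(B)$. If equality
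holds, it is embedded and regular.

Apply this to the image of an element of~$\fK$. Equality must hold, and only components with $c_1=0$ can be
multiply covered. The element is thus the disjoint union of a degree-one map onto a curve $C$ as
in~\eqref{enum_e}, possibly with ghosts, and of a stable map with $c_1=0$. By Theorem~\ref{ghost_thm} and
regularity, only finitely many such $C$ satisfy given bounds on the area and on~$e$. They are disjoint from the
union $\Gamma$ of the images of the real stable maps with $c_1=0$ that satisfy these bounds, and $\Gamma$ is
compact. We take the bounds large enough to cover both parts of every element of~$\fK$.

The windows of Section~\ref{limit_subs} can be taken arbitrarily small. Choose a system controlling all these
maps such that no window meets both $\Gamma$ and one of the curves~$C$. For small~$\nu$, a solution is then the
union of a part near some $C$ and a part near~$\Gamma$, and their equations and labelings are independent. By
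Theorem~\ref{ghost_thm}, the first part is $C^\infty$-close to~$C$. By the implicit function theorem, there is
exactly one such part for each labeling, and its weight is~$\lr C$. The second parts are the solutions that
define $Z_{B-[C],0}$. The signs multiply by Proposition~\ref{orient_prp}(1), and \eqref{enum_e} follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main_thm}(3)]
The map $\ve$ turns unions into products. By \eqref{enum_e}, the series under the logarithm is the product of a
series without the variables $t_i$ and of the generating series of the curves~$C$. Each $C$ is a union of
connected real curves and of conjugate pairs, and these pieces partition the constraints into nonempty subsets.
Conversely, pieces through disjoint sets of constraints are disjoint, by genericity. The second series is
therefore the exponential of the generating series of the pieces.

By Proposition~\ref{orient_prp}(2), the connected real curves contribute $\pm\E^{X,\phi}_{h,B}z^{h-1}$. For a
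conjugate pair, choose one of its two halves, of genus $h$ and degree~$A$; then $e=2h-2$. Moving $\zeta_i$ to the
other half composes the $i$-th evaluation with $\phi$ and reverses the orientation. This produces the insertions
$\mu_i-\phi^*\mu_i$.

It remains to see that the halves are counted by $\E^X_{h,A}$. A connected stable map of degree $A$ through these
constraints forms, with its conjugate, an element of~$\fK$ for large~$n$. It is thus one of the regular embedded
halves, possibly with ghosts. By Theorem~\ref{ghost_thm}, the count does not change when $J$ is replaced by a nearby
generic structure that is not real. It therefore equals the invariant of \cite[Theorem~1.5]{Zi}.
\end{proof}

\section{Computations and applications}
\label{appl_sec}

\subsection{Real point constraints}

\begin{prp}\label{dot_prp}
If a link $K$ has a marked point, and $a$ belongs to the component of $M$ containing that point, then
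$(a-a^{-1}-z)K=0$ in~$\cS_k$. In particular, setting every $a$ equal to~1 kills $\cS_k$ for $k>0$.
\end{prp}

\begin{proof}
Insert a curl next to the marked point, slide the point onto its loop, and apply (S1) at the crossing. The left
side is $(a-a^{-1})K$. The link $K_0$ has a split unknot with one arrow. Turning this unknot over reverses the
arrow, so $K_0=-K_0=0$. The link $K_\infty$ is $K$ with the arrow reversed, so the right side is~$zK$.
\end{proof}

We now evaluate at $a-a^{-1}=z$ by summing over orientations, as Lickorish and Millett~\cite{LM} do for links
in~$S^3$. Suppose $M$ is a connected rational homology sphere with $[M]=0$ in $H_3(X;\Q)$. This holds for all real
blowups of $(\P^3,\R\P^3)$ at points. By the exact sequence of the pair $(X,X-M)$, there is a homomorphism
$\ell\colon H_2(X-M;\Z)\to\Q$ with $\ell(m)=1$. Fix~$\ell$, an oriented trivialization of~$TM$, and a flat unitary
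connection on $L|_M$. The last exists because $c_1(L|_M)$ is torsion.

A unitary trivialization of $L|_K$ gives a connection form $\fI\varpi$ and turns $\theta$ into a map
$K\to\mathrm{GL}_3^+\R$. Let $[\theta]\in\Z_2$ be the sum of the classes of this map on the components. For an
orientation $o$ of~$K$, put
$$\mathrm{hol}(K,o)=(-1)^{[\theta]}\exp\bigg(\frac\fI2\int_{(K,o)}\varpi\bigg).$$
This does not depend on the trivialization. Let $|o|$ be the number of arrows opposite to~$o$, and let
$\lk(K,o)\in\Q$ be the linking number of $(K,o)$ with its push-off along the framing.

\begin{prp}\label{num_prp}
Let $q=\exp\hbar$. The assignments
$$z\mapsto q-q^{-1},\qquad T^A\mapsto q^{-\ell(A)},\qquad
K\mapsto\sum_o(-1)^{|o|}\,\mathrm{hol}(K,o)\,q^{\lk(K,o)}$$
define a homomorphism $\cP\colon\wh\cS_k\to\C((\hbar))$. Hence $\cP(Z_{B,k}(\mu_1,\ldots,\mu_l))$ is an invariant
count of real curves of all genera through $k$ real points.
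\end{prp}

\begin{proof}
We have $a\mapsto q$, and adding $\bigcirc$ doubles the sum. This gives (S2)--(S4). For (S1), fix an orientation of
the link outside the ball, with two ends entering it. The numbers $|o|$ and $\mathrm{hol}$ are the same for all ways
of completing the link inside. If entering and leaving ends alternate, the orientation extends to $K_0$ and
$K_\infty$ only, and the two terms cancel. Otherwise, it extends to $K_\pm$ and to exactly one smoothing, with
self-linking number~$w$. The self-linking numbers of $K_\pm$ are $w\pm1$ if this smoothing is~$K_0$, and $w\mp1$ if
it is~$K_\infty$. This gives~(S1). Finally, $\cS_k^+$ maps into $\C[[\hbar]]$, so $\cP$ extends to the completion.
\end{proof}

The exponent of $q$ attached to a curve is $\lk(K,o)-\ell([u_f])$. It is a version of Viro's encomplexed
writhe~\cite{Vi}.

\subsection{Two examples}

\begin{eg}
Take $X=\P^3$ with the standard conjugation, $L=\cO(2)$, and the trivial connection on~$L|_M$. The degree~3 curves
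through six general real points are one twisted cubic and 15 triples of disjoint lines. They are embedded and regular,
so the proof of \eqref{enum_e} applies to the standard complex structure. Add a multiple of the degree to $\ell$ so that
real lines have exponent zero, and put $y=q+q^{-1}$.

The 15 triples have the same sign, since marked triples of lines form a connected family of regular solutions and
renumbering the points preserves signs. Two oriented disjoint lines in $\R\P^3$ have linking number~$\pm\frac12$. If
$v=\pm1$ is the sign of the product of the three linking numbers of a triple, the sum over its orientations is
$$2(q^{3v}+3q^{-v})=y^3+vz^3.$$
Let $V$ be the sum of the 15 signs~$v$. Up to an overall sign, the invariant is
$$15\,y^3z^{-3}+V+2\ep\,q^wz^{-1},$$
where $\ep=\pm1$ and $w$ are the relative sign and the exponent of the cubic. Reflecting the six points replaces $V$
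by~$-V$. Invariance thus gives $Vz=\ep'q^{w'}-\ep q^w$, with $\ep'$ and $w'$ belonging to the reflected cubic. Since $V$
is odd, this forces $V=\pm1$ and $w=-\ep V$. Therefore
$$\cP(Z_{3,6})=\pm\Bigg(15\bigg(\frac{q+q^{-1}}{q-q^{-1}}\bigg)^{3}+\ep\,\frac{q+q^{-1}}{q-q^{-1}}\Bigg).$$
The weight of the connected curve changes with the points, and the disconnected curves compensate for it.
\end{eg}

\begin{eg}\label{quadric_eg}
Let $X\subset\P^4$ be the quadric $x_0^2+\cdots+x_4^2=0$ with the standard conjugation. It has no weak real
orientation, since $c_1(X)$ is three times the generator of $H^2(X;\Z)$. Every real plane cuts $X$ in a smooth conic,
so the moduli space of real conics is the Grassmannian of three-planes in~$\R^5$. This closed manifold is not
orientable. As $M=\emptyset$, no data along the real loci can correct this. Proposition~\ref{orient_prp} therefore has
no analogue for arbitrary real symplectic threefolds.
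\end{eg}

\end{document}
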